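\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem*{copyinner}{\copyname}
\newcommand{\copyname}{}
\newenvironment{theocopy}[1]{\renewcommand{\copyname}{Theorem~\ref{#1}}\begin{copyinner}}{\end{copyinner}}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\up}{\langle\mathcal{H}\rangle}
\newcommand{\err}{\mathsf{err}}
\newcommand{\frz}{\mathsf{frz}}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Critical windows and a logarithm-free characterization of thresholds]{Beyond Kahn--Kalai: Critical Windows and a Logarithm-Free Characterization of Thresholds}
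\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kahn--Kalai conjecture, proved by Park and Pham, locates the threshold $p_c$ of an increasing property up to a logarithmic factor. We prove two general results about what happens inside this gap, with no assumption on VC-dimension. First, if the minimal sets of the property are symmetric and $q$-spread, then its probability $\mu_p$ satisfies $\mu_{p-\sqrt{pq}}\le\mu_p^2$ for all $p\ge q$. Hence, for every graph $H$, the critical window for containing $H$ has width $O(\sqrt{p_c\,q})$, where $q$ is the fractional expectation threshold. In particular, either the logarithm can be removed or the threshold is sharp. Second, we characterize $p_c$ up to a constant factor for every increasing property with $p_c\le1/8$: it is the noise level at which one can no longer name a single element of a planted member. For spread planted sets in the symmetric setting, the resulting upper bound loses only a factor $1+O(\sqrt{q/p})$. Finally, a gap of $K$ in the Kahn--Kalai bound forces $2^{\Omega(K)}$ planted elements to be identifiable.
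\end{abstract}

\maketitle

\section{Introduction}

We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural one. Throughout, $\cH$ is a nonempty family of nonempty subsets of a finite set $X$, and $\up$ is the family of all subsets of $X$ that contain a member of $\cH$. We call $\cH$ \textbf{$\ell$-bounded} if its members have at most $\ell$ elements. The notation $W\sim X_p$ means that $W$ contains each element of $X$ independently with probability $\min\{p,1\}$. Put
\[
\mu_p\,\defeq\,\P[W\in\up],\qquad W\sim X_p.
\]
The \textbf{threshold} $p_c$ of $\cH$ is defined by $\mu_{p_c}=1/2$. A random set $Y$ is \textbf{$q$-spread} if $\P[S\subseteq Y]\le q^{|S|}$ for all $S\subseteq X$. The following theorem grew out of the work of Alweiss, Lovett, Wu, and Zhang \cite{ALWZ} on sunflowers. It is the fractional form of the Kahn--Kalai conjecture \cite{KK}, whose full form was proved by Park and Pham \cite{PP}. We quote it with the constant obtained by Bell \cite{Bell}.

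\begin{theo}[Frankston--Kahn--Narayanan--Park \cite{FKNP}]\label{theo:KK}
If $\cH$ is $\ell$-bounded and some $q$-spread random set takes its values in $\cH$, then $\mu_p>1/2$ for $p=48q\log(2\ell)$.
\end{theo}

The least admissible $q$ agrees, up to a factor of $2$, with the fractional expectation threshold of $\cH$, which is a lower bound on $p_c$ \cite{Tal}. By \cite{OAI}, it also agrees with the expectation threshold up to a constant factor. The logarithm is needed for the \textbf{coupon collector}, that is, the family of transversals of $\ell$ large disjoint blocks.

Balogh, Bernshteyn, Delcourt, Ferber, and Pham \cite{BBDFP} highlighted the problem of deciding when the logarithm is superfluous. For families of VC-dimension $d$, they replaced $\log\ell$ by $\log d+\log^*\ell$, both in the Kahn--Kalai bound and in the sunflower lemma. Since then, Ge, Wang, Xu, and Zhao \cite{GWXZ} have proved the Erd\H{o}s--Rado sunflower conjecture for bounded VC-dimension, and Shangguan \cite{Sh} has removed the term $\log^*\ell$ from the threshold bound. (A proof of the full sunflower conjecture by OpenAI is reported in \cite{CDF}.) However, the VC-dimension of the spanning structures one usually looks for in random graphs is a power of $\ell$, so these bounds do not help there. Our results hold regardless of VC-dimension, and none of the main inequalities involves $\ell$.

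Our first theorem shows that $q$ controls the \emph{width} of the threshold. Call $\cH$ \textbf{symmetrically $q$-spread} if it is invariant under a group $\Gamma$ of permutations of $X$ and, for every $S\in\cH$, the image of $S$ under a uniformly random element of $\Gamma$ is $q$-spread. The main example is the family of all copies of a graph or hypergraph $H$ on a given vertex set. Here there is a single orbit, and averaging over $\Gamma$ shows that the least such $q$ is exactly the least $q$ admissible in Theorem~\ref{theo:KK}.

\begin{theo}[First main result: the window inequality]\label{theo:window}
If $\cH$ is symmetrically $q$-spread and $q\le p\le1$, then
\[
\mu_{p-\sqrt{pq}}\,\le\,\mu_p\,\mu_{p-q}\,\le\,\mu_p^2.
\]
\end{theo}

The inequality holds on both sides of the threshold, so it can be iterated in either direction.

\begin{corl}\label{corl:window}
If $\cH$ is symmetrically $q$-spread, then for every integer $k\ge0$,
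\begin{align*}
\sqrt p\,\ge\,\sqrt{p_c}+k\sqrt q\quad&\Longrightarrow\quad\mu_p\,\ge\,1-2^{-k},\\
\sqrt p\,\le\,\sqrt{p_c}-k\sqrt q\quad&\Longrightarrow\quad\mu_p\,\le\,2^{-2^k}.
\end{align*}
\end{corl}

Thus, when $q\le p_c$, the probability $\mu_p$ climbs from $0.01$ to $0.99$ within an interval of length $O(\sqrt{p_c\,q})$. This gives a dichotomy for an arbitrary sequence of graphs $H$. Along any subsequence on which $p_c/q$ stays bounded, the logarithm can be dropped from Theorem~\ref{theo:KK}. Along any subsequence on which $p_c/q\to\infty$, the threshold is sharp, with relative width $O(\sqrt{q/p_c})$.

For example, let $H$ be any forest on $n$ vertices with maximum degree $\Delta$. A forest $S\subseteq K_n$ with $v$ vertices and $c$ components, none of them trivial, lies in a random copy of $H$ with probability at most $n^c\Delta^{v-c}/(n/e)^v\le(e^2\Delta/n)^{|S|}$. By Theorem~\ref{theo:KK} and Corollary~\ref{corl:window}, the window for containing $H$ has width $O(\Delta\sqrt{\log n}/n)$.

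For comparison, the Friedgut--Kalai theorem \cite{FK} bounds the relative width of a symmetric threshold by $O(\log(1/p_c)/\log|X|)$, which says nothing when $p_c$ is polynomially small. In that range, the theorems of Friedgut and Bourgain \cite{Fr} and their refinements \cite{Hat,KLLM} trace a coarse threshold back to a small local structure, and the qualitative part of the above dichotomy is in their spirit. To our knowledge, they do not give a width that is a power of $q/p_c$.

Our second result needs no symmetry and determines the order of $p_c$ itself. Suppose an adversary picks $Y\in\up$ and we are shown $Y\cup W$, where $W\sim X_p$. Our task is to name one element of $Y$. An \textbf{estimator} is a possibly randomized map $\varphi$ from subsets of $X$ to elements of $X$. Let
\[
\err(p)\,\defeq\,\inf_\varphi\,\max_{Y\in\up}\,\P[\varphi(Y\cup W)\notin Y].
\]

\begin{theo}[Second main result: a characterization of the threshold]\label{theo:point}
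For every $\cH$ and every $p$, we have $\err(p)\le2p/p_c$. If $p\le p_c\le1/8$, then also $\err(p)\ge p/(20p_c)$.
\end{theo}

The lower bound is easy, and the content lies in the upper bound. Its contrapositive is a way to prove that $p_c$ is small. For a random set $Y$ and an independent $W\sim X_p$, let
\[
\frz(Y,p)\,\defeq\,\E\Big[\max_{x\in X}\,\P[x\in Y\mid Y\cup W]\Big].
\]
This is the best success probability of an estimator that knows the law of $Y$. It is close to $1$ when some element is typically \emph{frozen}, meaning that it belongs to almost all of the posterior candidates for $Y$.

\begin{corl}[Kahn--Kalai with no logarithm]\label{corl:frozen}
If a random member $Y$ of $\up$ satisfies $\frz(Y,p)\le1-\delta$ with $\delta>0$, then $p_c\le2p/\delta$. Conversely, if $p_c\le1/8$, then some random member $Y$ of $\up$ satisfies $\frz(Y,p_c)\le19/20$.
\end{corl}

So, for $p_c\le1/8$, the logarithm can be removed from Theorem~\ref{theo:KK} exactly when some random member of $\up$ can be planted in noise of density $O(q)$ without freezing an element. If $Y$ is also spread, then even the constant factor disappears.

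\begin{theo}[Asymptotically lossless version]\label{theo:sharp}
Let $Y$ be a $q$-spread random member of $\up$, let $0<p\le1/2$, and suppose that $\frz(Y,p)\le1-\delta$ with $\delta>0$. Then
\[
\mu_{p+6\sqrt{pq/\delta}}\,\ge\,\delta/4.
\]
If, in addition, $\cH$ is symmetrically $q$-spread, then $\sqrt{p_c}\le\sqrt p+6\sqrt{q/\delta}$.
\end{theo}

For graphs this reads as follows. Add one copy of $H$ to $G(n,p)$, and suppose that the most popular edge of the resulting graph lies, on average, in at most $99\%$ of its copies of $H$. If $q\ll p\le1/2$, then the threshold for containing $H$ is at most $(1+o(1))p$.

Our last result says that a large gap in Theorem~\ref{theo:KK} always comes with exponentially many ``coupons.''

\begin{theo}[Many identifiable elements]\label{theo:many}
Let $k\ge1$ be an integer and let $Y$ be a $q$-spread random member of $\up$. Suppose that $p_c\ge10^6q\log(2k)$ and $p\le10^{-4}p_c$, and let $W\sim X_p$ be independent of $Y$. Then there is a randomized map $\Phi$, whose values are sets of at most $k$ elements, such that $\E\,|\Phi(Y\cup W)\cap Y|\ge0.9k$.
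\end{theo}

The exponential dependence of $k$ on $p_c/q$ cannot be improved, because the members of a coupon collector have only $2^{\Theta(p_c/q)}$ elements.

Planted models were brought to this subject by Mossel, Niles-Weed, Sun, and Zadik \cite{MNSZ1,MNSZ2}, who related the recovery of a \emph{positive fraction} of $Y$ to first moment thresholds. Theorem~\ref{theo:point} shows that the recovery of a \emph{single element} is governed by the true threshold. The hypothesis that no edge lies in too many copies goes back to Johansson, Kahn, and Vu \cite{JKV}. They need every edge to lie in at most a constant times the average number of copies, along a random deletion process. We need only the bound $99\%$, at one density, in the planted model.

We leave two natural targets open. First, Theorem~\ref{theo:KK} and Corollary~\ref{corl:window} give windows of width $O(q\sqrt{\log(2\ell)})$. We do not prove the bound $O(q)$, which would be optimal for perfect matchings. Second, we obtain no new bound for sunflowers. If $\cH$ has no $r$ pairwise disjoint members, then a random partition of $X$ into $2r$ parts shows that $p_c>1/(2r)$, so $\frz(Y,\delta/(4r))\ge1-\delta$ for every random member $Y$. This is an analogue, with no dependence on $\ell$, of the ``popular element'' step of Erd\H{o}s and Rado. We were unable to iterate it to obtain the bound $(Cr)^\ell$.

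We prove Theorem~\ref{theo:window} and Corollary~\ref{corl:window} in \S\ref{sec:window}, and Theorem~\ref{theo:point} and Corollary~\ref{corl:frozen} in \S\ref{sec:point}. These two sections are independent of each other. They are combined in \S\ref{sec:sharp} to prove Theorem~\ref{theo:sharp}. Theorem~\ref{theo:many} is proved in \S\ref{sec:many}, and its proof is the only one that uses Theorem~\ref{theo:KK}.

\section{Critical windows: Proof of Theorem~\ref{theo:window}}\label{sec:window}

\subsection{Preliminaries}

For a set $A\subseteq X$ and $\alpha\in[0,1]$, the \textbf{thinning} $A_\alpha$ is obtained by keeping each element of $A$ independently with probability $\alpha$. A family $\cU$ of subsets of $X$ is \textbf{increasing} if it is closed under taking supersets. We write $\mu_p(\cU)$ for its probability under $X_p$, so that $\mu_p=\mu_p(\up)$. We use Harris's inequality \cite{Har} in the following form: under $X_p$, conditioning on a decreasing event cannot increase the expectation of an increasing function.

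The next lemma is not new. In substance, it is the solution of Talagrand's thinning problem by Fang and Wang \cite{FW}, which builds on the method of Li \cite{Li}. Since we need the exact constant, we include a proof, modeled on the argument presented by Park and Talagrand \cite{PT}.

\begin{lemma}[Thinning lemma]\label{lemma:thin}
Let $Y$ be $q$-spread, where $q>0$. Let $\alpha\in[0,1)$ and define $r$ by $\frac r{1-r}=\frac{q\alpha}{1-\alpha}$. Then $\P[Y_\alpha\in\cU]\le\mu_r(\cU)$ for every increasing family $\cU$.
\end{lemma}

\begin{proof}
We may assume that $\alpha>0$ and $\mu_r(\cU)<1$. Expand the multilinear extension of the indicator of the complement of $\cU$ around $(r,\ldots,r)$:
\[
f(z)\,\defeq\,\sum_{D\notin\cU}\ \prod_{x\in D}z_x\prod_{x\notin D}(1-z_x)\,=\,\sum_{S\subseteq X}c_S\prod_{x\in S}(z_x-r).
\]
As $f$ takes only the values $0$ and $1$ on $\{0,1\}^X$, its first two moments under $X_r$ coincide:
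\[
c_\varnothing\,=\,\sum_{S\subseteq X}c_S^2\,\big(r(1-r)\big)^{|S|}\,=\,1-\mu_r(\cU).
\]
Define a random vector $\zeta$ by setting $\zeta_x=r$ for $x\notin Y$, $\zeta_x=1$ for $x\in Y_\alpha$, and $\zeta_x=\frac{r-\alpha}{1-\alpha}$ for $x\in Y\setminus Y_\alpha$. Given $Y$, its coordinates are independent and have mean $r$, and those in $Y$ have variance $(1-r)^2\alpha/(1-\alpha)=r(1-r)/q$. Hence $\E f(\zeta)=c_\varnothing$, and
\[
\E f(\zeta)^2\,=\,\sum_{S\subseteq X}c_S^2\;\P[S\subseteq Y]\left(\frac{r(1-r)}q\right)^{|S|}\,\le\,c_\varnothing.
\]
If $Y_\alpha\in\cU$, then every $D\notin\cU$ misses some $x\in Y_\alpha$. For this $x$ we have $1-\zeta_x=0$, so $f(\zeta)=0$. By the Cauchy--Schwarz inequality,
\[
\P[Y_\alpha\notin\cU]\,\ge\,\P[f(\zeta)\ne0]\,\ge\,\frac{(\E f(\zeta))^2}{\E f(\zeta)^2}\,\ge\,c_\varnothing\,=\,1-\mu_r(\cU).\qedhere
\]
\end{proof}

\subsection{Undoing the conditioning}

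We prove a statement stronger than Theorem~\ref{theo:window}. However unlikely the event $W\in\up$ may be, a slight thinning cancels all the advantage gained by conditioning on it.

\begin{theo}\label{theo:dom}
Let $\cH$ be symmetrically $q$-spread, let $q\le p\le1$, and put $\rho\defeq1-\sqrt{q/p}$. If $W\sim X_p$, then for every increasing family $\cU$,
\[
\P\big[W_\rho\in\cU\ \big|\ W\in\up\big]\,\le\,\mu_{p-q}(\cU).
\]
\end{theo}

\begin{proof}
Order $\cH$ uniformly at random, independently of $W$. On the event $W\in\up$, let $F$ be the first member of $\cH$ contained in $W$. Let $Y$ have the conditional law of $F$ given $W\in\up$. The laws of $W$ and of the order are $\Gamma$-invariant, and hence so is the law of $Y$. It is therefore a mixture of uniform distributions on orbits, which shows that $Y$ is $q$-spread.

Fix the order and a member $S\in\cH$ for which the event $F=S$ has positive probability. This event says that $S\subseteq W$ and that $S\cup(W\setminus S)$ contains no earlier member. The second condition is decreasing in $W\setminus S$. So, given $F=S$, we have $W=S\cup N$, where $N$ has the law $(X\setminus S)_p$ conditioned on a decreasing event. The function $N\mapsto\P[(S\cup N)_\rho\in\cU]$ is increasing, so by Harris's inequality we may drop the conditioning to get an upper bound:
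\[
\P[W_\rho\in\cU\mid F=S]\,\le\,\P[S_\rho\cup W'\in\cU],
\]
where $W'\sim X_{\rho p}$ is independent of everything else. The right-hand side does not depend on the order. Averaging over the order and $S$, we obtain
\[
\P\big[W_\rho\in\cU\ \big|\ W\in\up\big]\,\le\,\P[Y_\rho\cup W'\in\cU].
\]
For each value of $W'$, apply Lemma~\ref{lemma:thin} to the increasing family $\{A:A\cup W'\in\cU\}$. This replaces $Y_\rho$ by an independent set with law $X_r$, where $r\le q\rho/(1-\rho)=\rho\sqrt{pq}$. Its union with $W'$ is a binomial random set of density at most
\[
\rho p+\rho\sqrt{pq}\,=\,p\big(1-\sqrt{q/p}\big)\big(1+\sqrt{q/p}\big)\,=\,p-q.\qedhere
\]
\end{proof}

\subsection{The window}

We can now deduce our first main result.

\begin{theocopy}{theo:window}
If $\cH$ is symmetrically $q$-spread and $q\le p\le1$, then $\mu_{p-\sqrt{pq}}\le\mu_p\,\mu_{p-q}\le\mu_p^2$.
\end{theocopy}

\begin{proof}
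Take $\cU=\up$ in Theorem~\ref{theo:dom}. Since $W_\rho\in\up$ implies $W\in\up$, the conditional probability there equals $\mu_{\rho p}/\mu_p$. Finally, $\rho p=p-\sqrt{pq}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:window}]
For $x\ge0$, put $m(x)\defeq\mu_{qx^2}$. We claim that $m(x)\le m(x+1)^2$. This is trivial if $q(x+1)^2>1$. Otherwise, apply Theorem~\ref{theo:window} with $p=q(x+1)^2$, for which $p-\sqrt{pq}=qx(x+1)\ge qx^2$. By induction,
\begin{equation}\label{eq:iterate}
m(x)\,\le\,m(x+k)^{2^k}\qquad\text{for all }x\ge0\text{ and all integers }k\ge0.
\end{equation}
Let $x_c\defeq\sqrt{p_c/q}$, so that $m(x_c)=1/2$. Taking $x=x_c$ gives $m(x_c+k)\ge2^{-2^{-k}}\ge1-2^{-k}$. If $k\le x_c$, then taking $x=x_c-k$ gives $m(x_c-k)\le2^{-2^k}$. Both assertions follow because $m$ is nondecreasing.
\end{proof}

\section{Naming a planted element: Proof of Theorem~\ref{theo:point}}\label{sec:point}

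\subsection{The estimator}

Given the observed set $Z$, the estimator generates some noise of its own. It then adds the elements of $Z$ in random order until a member of $\cH$ appears, and names the last element added. The point is that an element of $W$ is no more useful than an element of the estimator's own noise, whose total usefulness is bounded.

Give each $x\in X$ an independent exponential arrival time of mean $1$, and let $V_s$ be the set of elements that have arrived by time $s$. Then $V_s\sim X_{1-e^{-s}}$. Let
\[
T\,\defeq\,\min\{s:V_s\in\up\}.
\]
Say that $x$ is \textbf{pivotal} for $A\subseteq X$ if $A\setminus\{x\}\notin\up$ and $A\cup\{x\}\in\up$. This does not depend on whether $x\in A$. For $a\in(0,\infty]$, $Z\in\up$, and $x\in Z$, define
\[
w_a(Z,x)\,\defeq\,\int_0^a\!\!\int_0^1\P\big[x\notin V_s\text{ and $x$ is pivotal for }V_s\cup Z_\alpha\big]\,d\alpha\,ds,
\]
where the thinning is independent of $V_s$. The inner integral is a Shapley value, written in the integral form of Owen \cite{Owen}.

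\begin{lemma}\label{lemma:total}
For every $Z\in\up$, we have $\sum_{x\in Z}w_a(Z,x)=\E\min\{T,a\}$.
\end{lemma}

\begin{proof}
For a fixed set $V$, Russo's formula gives
\[
\frac d{d\alpha}\,\P[V\cup Z_\alpha\in\up]\,=\,\sum_{x\in Z\setminus V}\P[x\text{ is pivotal for }V\cup Z_\alpha].
\]
As $Z\in\up$, the integral of the left-hand side over $[0,1]$ is $1$ if $V\notin\up$ and $0$ otherwise. Taking $V=V_s$, we see that the sum in the lemma equals $\int_0^a\P[T>s]\,ds$.
\end{proof}

We may therefore define an estimator $\varphi_a$ that, on input $Z\in\up$, returns $x\in Z$ with probability $w_a(Z,x)/\E\min\{T,a\}$. Its behavior on other inputs is irrelevant.

\subsection{The weight of the noise}

Fix $Y\in\up$ and $p\in(0,1)$. Let $W\sim X_p$ be independent of the arrival times, and put
\[
G_Y(\alpha,s)\,\defeq\,\P\big[V_s\cup(Y\cup W)_\alpha\notin\up\big],\qquad G_Y(\alpha,\infty)\,\defeq\,0.
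\]

\begin{lemma}\label{lemma:noise}
For every $a\in(0,\infty]$,
\[
\E\min\{T,a\}\cdot\P[\varphi_a(Y\cup W)\notin Y]\,\le\,\int_0^1\big(G_Y(\alpha,0)-G_Y(\alpha,a)\big)\,\frac{p\,d\alpha}{1-\alpha p}.
\]
\end{lemma}

\begin{proof}
The set $A\defeq V_s\cup(Y\cup W)_\alpha$ omits the elements of $X$ independently. The probability $b_x$ of omitting $x$ is $e^{-s}(1-\alpha)$ for $x\in Y$ and $e^{-s}(1-\alpha p)$ for $x\notin Y$. Let $\pi_x=\pi_x(\alpha,s)$ be the probability that $x$ is pivotal for $A$. The quantity $G_Y(\alpha,s)$ is a multilinear function of the numbers $b_x$, with partial derivatives $\pi_x$. Since $\partial b_x/\partial s=-b_x$,
\begin{equation}\label{eq:russo}
-\frac\partial{\partial s}G_Y(\alpha,s)\,=\,\sum_{x\in X}b_x\pi_x\,\ge\,(1-\alpha p)\,e^{-s}\sum_{x\notin Y}\pi_x.
\end{equation}
For $x\notin Y$, the three events ``$x\in W$,'' ``$x\notin V_s$,'' and ``$x$ is pivotal for $A$'' are independent. Hence the left-hand side in the lemma equals
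\[
\E\sum_{x\in W\setminus Y}w_a(Y\cup W,x)\,=\,\int_0^1\!\!\int_0^a p\,e^{-s}\sum_{x\notin Y}\pi_x\;ds\,d\alpha.
\]
It remains to insert \eqref{eq:russo} and integrate over $s$.
\end{proof}

We will evaluate the integral in Lemma~\ref{lemma:noise} by the substitution $1-\alpha p=e^{-v}$. As $\alpha$ runs over $[0,1]$, the variable $v$ runs over $[0,t]$, where $t\defeq-\ln(1-p)$. The set $(Y\cup W)_\alpha$ contains a thinning $W_\alpha$, which has the same law as $V_v$. Thus
\begin{equation}\label{eq:subst}
dv\,=\,\frac{p\,d\alpha}{1-\alpha p}\qquad\text{and}\qquad G_Y(\alpha,0)\,\le\,\P[T>v].
\end{equation}

\subsection{The two bounds}

Both halves of our second main result now follow.

\begin{theocopy}{theo:point}
For every $\cH$ and every $p$, we have $\err(p)\le2p/p_c$. If $p\le p_c\le1/8$, then also $\err(p)\ge p/(20p_c)$.
\end{theocopy}

\begin{proof}
We may assume that $0<p\le p_c$.

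\medskip
\textbf{Upper bound.} By Lemma~\ref{lemma:noise} with $a=\infty$ and \eqref{eq:subst}, every $Y\in\up$ satisfies
\[
\P[\varphi_\infty(Y\cup W)\notin Y]\,\le\,\frac{\E\min\{T,t\}}{\E T}\,\le\,\frac t{\E T}.
\]
Let $t_c\defeq-\ln(1-p_c)$. Then $\P[T>t_c]=1/2$, so $\E T\ge t_c/2$. The function $p\mapsto-\ln(1-p)$ is convex and vanishes at $0$, so $t/t_c\le p/p_c$. Hence $\err(p)\le2p/p_c$.

\medskip
\textbf{Lower bound.} Put $P\defeq4p_c\le1/2$. Take $R\sim X_P$ independent of $W$, and let $Z\defeq R\cup W$. Split $R$ into two parts by fair coin tosses. Each part has law $X_{2p_c}$, which dominates the union of two independent sets with law $X_{p_c}$. So each part lies in $\up$ with probability at least $3/4$, and $R$ contains two disjoint members of $\cH$ with probability at least $1/2$.

Given $Z$, the events $x\notin R$, for $x\in X$, are independent, and each has probability at least
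\[
\frac{p(1-P)}{P+p-Pp}\,\ge\,\frac p{10p_c}.
\]
Let $\varphi$ be any estimator and put $x\defeq\varphi(Z)$. Given $Z$ and $x$, the event $x\notin R$ is independent of $R\setminus\{x\}$. Moreover, $R\setminus\{x\}\in\up$ whenever $R$ contains two disjoint members. Therefore
\[
\P[x\notin R\text{ and }R\in\up]\,\ge\,\frac p{10p_c}\;\P[R\setminus\{x\}\in\up]\,\ge\,\frac p{20p_c}.
\]
If $Y$ has the law of $R$ conditioned on $R\in\up$, it follows that every estimator errs on $Y\cup W$ with probability at least $p/(20p_c)$. In particular, each estimator does so for some fixed value of $Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:frozen}]
If $\frz(Y,p)\le1-\delta$, then every estimator errs on $Y\cup W$ with probability at least $\delta$, so $\delta\le\err(p)\le2p/p_c$. For the converse, use the random set $Y$ from the lower bound above, with $p=p_c$.
\end{proof}

\section{Removing the constant factor: Proof of Theorem~\ref{theo:sharp}}\label{sec:sharp}

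In \S\ref{sec:point} the term $G_Y(\alpha,a)$ of Lemma~\ref{lemma:noise} played no role. When $Y$ is spread, the thinning lemma shows that this term cancels most of $G_Y(\alpha,0)$.

\begin{theocopy}{theo:sharp}
Let $Y$ be a $q$-spread random member of $\up$, let $0<p\le1/2$, and suppose that $\frz(Y,p)\le1-\delta$ with $\delta>0$. Then $\mu_{p+6\sqrt{pq/\delta}}\ge\delta/4$. If, in addition, $\cH$ is symmetrically $q$-spread, then $\sqrt{p_c}\le\sqrt p+6\sqrt{q/\delta}$.
\end{theocopy}

\begin{proof}
Keep the notation of \S\ref{sec:point}, let $G$ be the average of $G_Y$ over $Y$, and put
\[
a\,\defeq\,\sqrt{8pq/\delta},\qquad\eta\,\defeq\,\min\{1,q/a\},\qquad\beta\,\defeq\,\P[T\le t+2a].
\]
The estimator $\varphi_a$ errs with probability at least $\delta$, and $\E\min\{T,a\}\ge a(1-\beta)$. So Lemma~\ref{lemma:noise} gives
\begin{equation}\label{eq:sharp}
\delta a(1-\beta)\,\le\,\int_0^1\big(G(\alpha,0)-G(\alpha,a)\big)\,\frac{p\,d\alpha}{1-\alpha p}.
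\end{equation}
Since $p\le1/2$, the range $\alpha\ge1-\eta$ contributes at most $2p\eta\le2pq/a$.

Suppose that $0\le\alpha<1-\eta$, so that $\eta=q/a$. Let $r$ be as in Lemma~\ref{lemma:thin}. Then
\[
-\ln(1-r)\,\le\,\frac r{1-r}\,\le\,\frac q\eta\,=\,a.
\]
The set $(Y\cup W)_\alpha$ has the same law as $Y_\alpha\cup(W'\setminus Y)$, where $W'\sim X_{\alpha p}$ is independent of everything else. Hence $G(\alpha,a)\ge\P[V_a\cup W'\cup Y_\alpha\notin\up]$. By Lemma~\ref{lemma:thin}, this probability does not increase when $Y_\alpha$ is replaced by an independent copy of $V_a$. The resulting union has the law of $V_{v+2a}$, and so
\[
G(\alpha,a)\,\ge\,\P[T>v+2a].
\]
Together with \eqref{eq:subst}, this bounds the contribution of the range $\alpha<1-\eta$ by
\[
\int_0^t\P[v<T\le v+2a]\,dv\,\le\,2a\beta.
\]
Indeed, for a given $T$, the admissible $v$ form an interval of length at most $2a$, which is empty unless $T\le t+2a$.

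Dividing \eqref{eq:sharp} by $a$, we obtain $\delta(1-\beta)\le2\beta+2pq/a^2=2\beta+\delta/4$. As $\delta\le1$, this gives $\beta\ge\delta/4$. Now $\beta=\mu_{p'}$ for
\[
p'\,=\,1-e^{-t-2a}\,\le\,p+2a\,\le\,p+6\sqrt{pq/\delta},
\]
which proves the first assertion.

For the second, note that $\sqrt{p'}\le\sqrt p+3\sqrt{q/\delta}$. Let $k\defeq\lceil\log\log(4/\delta)\rceil$, which is at most $\log(4/\delta)\le3/\sqrt\delta$. By \eqref{eq:iterate}, the probability of $\up$ at density $(\sqrt{p'}+k\sqrt q)^2$ is at least $(\delta/4)^{2^{-k}}\ge1/2$. Hence $\sqrt{p_c}\le\sqrt{p'}+k\sqrt q\le\sqrt p+6\sqrt{q/\delta}$.
\end{proof}

\section{Counting coupons: Proof of Theorem~\ref{theo:many}}\label{sec:many}

We run the argument of \S\ref{sec:point} with a truncated distance to $\up$ in place of its indicator.

\begin{theocopy}{theo:many}
Let $k\ge1$ be an integer and let $Y$ be a $q$-spread random member of $\up$. Suppose that $p_c\ge10^6q\log(2k)$ and $p\le10^{-4}p_c$, and let $W\sim X_p$ be independent of $Y$. Then there is a randomized map $\Phi$, whose values are sets of at most $k$ elements, such that $\E\,|\Phi(Y\cup W)\cap Y|\ge0.9k$.
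\end{theocopy}

Throughout this section we assume the hypotheses of the theorem and put $a\defeq p_c/240$. For $A\subseteq X$ and $Z\in\up$, let
\[
d(A,Z)\,\defeq\,\min\big\{k,\ \min\{|B|:B\subseteq Z,\ A\cup B\in\up\}\big\}.
\]

\begin{lemma}\label{lemma:far}
We have $\P[d(V_a,Y\cup W)<k]\le1/20$.
\end{lemma}

\begin{proof}
Suppose not. The set $U\defeq V_a\cup W$ is binomial, has density at most $a+p\le p_c/120$, and is independent of $Y$. Let $\mathcal E$ be the event that $U\cup B\in\up$ for some $B\subseteq Y$ with $|B|<k$. Then $\P[\mathcal E]>1/20$. So, with probability greater than $1/40$, the set $U$ satisfies $\P[\mathcal E\mid U]\ge1/40$.

Fix such a $U$, condition on $\mathcal E$, and choose a witness $B$ for each value of $Y$. For $S\ne\varnothing$, the conditional probability that $S\subseteq B$ is at most $40q^{|S|}$, so $B$ is $40q$-spread. Apply Theorem~\ref{theo:KK} to the $k$-bounded family of these witnesses. It shows that an independent binomial set $U'$ of density $1920q\log(2k)\le p_c/240$ satisfies $U\cup U'\in\up$ with probability greater than $1/2$. (This is trivial if some witness is empty.) Averaging over $U$ gives $\mu_{p_c/80}>1/80$. Taking the union of $80$ independent sets with law $X_{p_c/80}$, we get $1-\mu_{p_c}<(1-1/80)^{80}<1/2$, contrary to the definition of $p_c$.
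\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:many}]
Put $\Delta_x(A,Z)\defeq d(A\setminus\{x\},Z)-d(A\cup\{x\},Z)\ge0$. If $x\in Z$, then $\Delta_x(A,Z)\le1$. Adding $x$ to $Z$ cannot increase $d(A\setminus\{x\},Z)$ and does not change $d(A\cup\{x\},Z)$, so
\begin{equation}\label{eq:delta}
\Delta_x(A,Z\cup\{x\})\,\le\,\Delta_x(A,Z).
\end{equation}
For $Z\in\up$ and $x\in Z$, define
\[
w(Z,x)\,\defeq\,\frac1a\int_0^a\!\!\int_0^1\E\big[\mathbf 1_{\{x\notin V_s\}}\,\Delta_x(V_s\cup Z_\alpha,Z)\big]\,d\alpha\,ds\ \in\,[0,1].
\]
We sum over $x$ and integrate over $\alpha$ as in Lemma~\ref{lemma:total}. Since $d(V_s\cup Z,Z)=0$, this gives
\begin{equation}\label{eq:mass}
\sum_{x\in Z}w(Z,x)\,=\,\frac1a\int_0^a\E\,d(V_s,Z)\,ds,
\end{equation}
a number between $\E\,d(V_a,Z)$ and $k$. The polytope of vectors in $[0,1]^Z$ with sum at most $k$ has integral vertices. Hence there is a random set $\Phi(Z)\subseteq Z$ of size at most $k$ that contains each $x\in Z$ with probability $w(Z,x)$. By \eqref{eq:mass} and Lemma~\ref{lemma:far},
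\begin{equation}\label{eq:size}
\E\,|\Phi(Y\cup W)|\,\ge\,0.95k.
\end{equation}

It remains to count the wrong guesses. Fix a value of $Y$, write $Z\defeq Y\cup W$ and $A\defeq V_s\cup Z_\alpha$, and let $D(\alpha,s)\defeq\E\,d(A,Z)\in[0,k]$. For $x\notin Y$, the pair $(A\setminus\{x\},Z\setminus\{x\})$ is independent of whether $x$ belongs to $W$ and to $V_s$. Keeping only the terms with $x\notin Y\cup W$, we find that
\[
-\frac{\partial D}{\partial s}\,=\,\sum_{x\in X}\E\big[\mathbf 1_{\{x\notin A\}}\,\Delta_x(A,Z)\big]\,\ge\,(1-p)\,e^{-s}\sum_{x\notin Y}\E\,\Delta_x(A,Z\setminus\{x\}).
\]
By the same independence and \eqref{eq:delta},
\begin{align*}
\E\,|\Phi(Z)\setminus Y|\,&=\,\frac1a\int_0^1\!\!\int_0^a p\,e^{-s}\sum_{x\notin Y}\E\,\Delta_x(A,Z\cup\{x\})\,ds\,d\alpha\\
&\le\,\frac p{(1-p)a}\int_0^1\big(D(\alpha,0)-D(\alpha,a)\big)\,d\alpha\,\le\,\frac{pk}{(1-p)a}\,\le\,0.05k.
\end{align*}
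Averaging over $Y$ and subtracting from \eqref{eq:size} completes the proof.
\end{proof}

\end{document}
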